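\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{pps}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{THEO}{Theorem}
\renewcommand{\theTHEO}{\Alph{THEO}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[The spectral measure of percolation on general graphs]{A continuous part for the spectral measure of percolation on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every sofic graph with degrees between $3$ and $\Delta$, the expected spectral measure of Bernoulli percolation with $0<p<1$ has a continuous part if, and only if, infinite clusters occur. This covers the Cayley graphs of all amenable groups. It follows from a statement about finite graphs that needs no geometric hypothesis: a giant cluster forces linearly many distinct eigenvalues on average. The proof uses graph continued fractions and essential vertices. As an application, we determine when the lamplighter walk over a sofic group has a purely atomic spectral measure.
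\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $G$ be a simple graph of bounded degree and let $0<p<1$. In \emph{bond percolation} the edges of $G$, and in \emph{site percolation} its vertices, are independently open with probability $p$ and closed otherwise. We call these random edges or vertices \emph{elements}. The graph $G_p$ has the same vertices as $G$, and its edges are the open edges, or the edges with two open ends, respectively. Its components are the \emph{clusters}. All our results hold for both models.

Given a root $o$, the \emph{expected spectral measure} $\mu_p$ is the probability measure whose $j$-th moment is the expected number of closed walks of length $j$ at $o$ in $G_p$. The rooted graph $(G,o)$ may itself be random. If all clusters are finite, then $\mu_p$ is purely atomic. An infinite cluster does not remove the atoms, which on $\Z^d$ remain dense in the spectrum~\cite{CCFST,Veselic}. The problem is whether it produces anything else. This was answered for two kinds of graphs.

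\begin{THEO}[Bordenave, Sen and Vir\'ag~\cite{BSV}]\label{bsv}
For bond percolation on $\Z^2$, and on a regular tree of degree at least three, $\mu_p$ has a continuous part if, and only if, $p$ is larger than the critical probability.
\end{THEO}

Their proofs use planarity in the first case and the absence of cycles in the second. They ask in~\cite[Sec.~1]{BSV} what happens on $\Z^d$, and on other graphs. Recently, Knowles and Polzer~\cite{KP} estimated the continuous part in a different model, that of randomly sprinkled graphs. The finer question of absolutely continuous spectrum for individual clusters has been studied on trees~\cite{Bordenave,BO}.

Connectivity alone cannot be the reason for a continuous part, as the following result shows.

\begin{THEO}[Grigorchuk and \.Zuk~\cite{GZ}]\label{gz}
The lamplighter group $(\Z/2\Z)\wr\Z$ has a $4$-regular Cayley graph whose spectral measure is purely atomic.
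\end{THEO}

This example was later explained in terms of percolation. Let $\Gamma$ be a group with a fixed Cayley graph, and let $\Lambda$ be a nontrivial finite group. In one step of the \emph{lamplighter walk} on $\Lambda\wr\Gamma$, the walker gives a uniform value in $\Lambda$ to the lamp at its position, moves to a uniform neighbor, and does the same to the lamp there.

\begin{THEO}[Lehner, Neuhauser and Woess~\cite{LNW}]\label{lnw}
If site percolation on $\Gamma$ with $p=1/|\Lambda|$ has only finite clusters, then the spectral measure of the lamplighter walk on $\Lambda\wr\Gamma$ is purely atomic.
\end{THEO}

In this work we show that, for $p<1$, an infinite cluster does produce a continuous part, whatever the geometry of $G$. Call $(G,o)$ \emph{sofic} if it is a local weak limit of finite graphs of uniformly bounded degree~\cite{AL}. The Cayley graphs of sofic groups are examples, and these groups include all finitely generated amenable or residually finite groups.

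\begin{thm}[Continuous part]\label{continuous}
Let $(G,o)$ be sofic with minimum degree at least three, and let $0<p<1$. Then $\mu_p$ has a continuous part if, and only if, the cluster of $o$ is infinite with positive probability.
\end{thm}

The lattices $\Z^d$ are special cases, but no growth, isoperimetric or distance estimate is used. By Theorem~\ref{gz}, the hypothesis $p<1$ cannot be omitted. We also obtain the converse of Theorem~\ref{lnw} for sofic $\Gamma$.

Theorem~\ref{continuous} comes from a result about finite graphs. Denote by $\nu(H)$ the number of distinct eigenvalues of the adjacency matrix of a graph $H$.

\begin{thm}[Distinct eigenvalues]\label{distinct}
For all $\Delta\geq3$, $0<p<1$ and $\beta>0$ there is $c>0$ with the following property. Let $G$ have $n$ vertices and degrees between $3$ and $\Delta$, and let $\ell\geq1/c$. If the expected number of vertices in clusters of size at least $\ell$ is at least $\beta n$, then
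\[\E\sum_{|K|\geq c\ell}\nu(K)\geq cn,\]
where the sum is over the clusters $K$ of size at least $c\ell$.
\end{thm}

The proof uses two notions from the Gallai--Edmonds theory of matching polynomials, due to Godsil~\cite{Godsil} and Ku and Wong~\cite{KW}, in the form given by Spier~\cite{Spier}. There, each vertex carries a graph continued fraction, and the vertex is $\theta$-essential when this fraction vanishes at $\theta$. Spier proves his stability lemma by changing the weight of a single vertex and following the effect on these fractions.

We apply these two notions to the characteristic polynomial, and let percolation make a similar change. A random tree hanging at a vertex alters its continued fraction, and only one value of the alteration makes the vertex $\theta$-essential. It follows that a set of such vertices can be thinned while the number of eigenvalues it detects stays almost the same. We thin a set of positive density down to one vertex per cluster. Each thinning requires a minor of the resolvent to be nonzero. The main novelty is Proposition~\ref{rank}, which provides these minors in an arbitrary graph.

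Section~\ref{cfs} introduces graph continued fractions and proves our stability lemma. Section~\ref{linked} constructs the nonzero minors. In Section~\ref{proof} we prove Theorem~\ref{distinct}, and in Section~\ref{applications} we deduce Theorem~\ref{continuous} and its consequence for lamplighter groups.

\section{Graph Continued Fractions}\label{cfs}

In this section $H$ is a finite graph with adjacency matrix $A$, characteristic polynomial $\phi(H)$ and distance $d$. The distance between different components is infinite. We write $\delta_u$ for the indicator vector of a vertex $u$.

\begin{dfn}[Graph continued fraction]
The graph continued fraction of $H$ at $u$ is $\alpha_u(H):=\phi(H)/\phi(H\setminus u)$. The vertex $u$ is $\theta$-essential if $\alpha_u(H)(\theta)=0$.
\end{dfn}

For forests this is the definition in~\cite{Spier}. By Cramer's rule,
\begin{equation}\label{walks}
\frac1{\alpha_u(H)(x)}=\big((x-A)^{-1}\big)_{uu}=\sum_{j\geq0}\frac{(A^j)_{uu}}{x^{j+1}}.
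\end{equation}
Hence $u$ is $\theta$-essential if, and only if, some eigenvector for $\theta$ is nonzero at $u$. If $H$ is the union of two graphs $H'$ and $F$ that have only $u$ in common, then a Schur complement gives
\begin{equation}\label{gluing}
\alpha_u(H)=\alpha_u(H')-g_F,\qquad g_F(x):=x-\alpha_u(F)(x)=b^{T}(x-A_{F\setminus u})^{-1}b,
\end{equation}
where $b$ is the indicator vector of the neighbors of $u$ in $F$.

For a set of vertices $S$, let $\mathcal K(S)$ be the span of the vectors $A^j\delta_u$ with $u\in S$ and $j\geq0$, and put $\kappa(S):=\dim\mathcal K(S)$. Let $E_\theta(S)$ be the space of vectors in $\ker(\theta-A)$ that vanish on $S$. Then
\begin{equation}\label{hidden}
\mathcal K(S)^\perp=\bigoplus_\theta E_\theta(S).
\end{equation}
The function $\kappa$ is increasing. If $S$ has at most one vertex in each component, then $\kappa(S)$ is at most the sum of $\nu(K)$ over the components $K$ that meet $S$.

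A \emph{packing} on $S$ is a function $y:S\to[0,\infty)$ with $y_u+y_v\leq d(u,v)$ for all distinct $u,v\in S$. Our only direct lower bound for $\kappa$ is a version of the classical fact that $\nu$ exceeds the diameter.

\begin{lem}\label{paths}
Let $y$ be a packing on $S$, and assume that each $u\in S$ has a vertex at distance at least $y_u$ in its component. Then $\kappa(S)\geq\sum_uy_u$.
\end{lem}
\begin{proof}
The vectors $A^j\delta_u$ with $0\leq j<y_u$ are supported on $\{v:d(u,v)<y_u\}$, and these sets are disjoint. For fixed $u$ they are independent, because $A^j\delta_u$ is the first of them to be nonzero at distance $j$ from $u$.
\end{proof}

\begin{dfn}[Linked sets]
Let $I$ and $J$ be disjoint sets of the same size. We say that $I$ is linked to $J$ if there are real numbers $y_u$, $u\in I\cup J$, such that $y_u+y_v\leq d(u,v)$ on $I\times J$ and the matrix
\begin{equation}\label{matrixN}
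N_{uv}:=\text{number of paths of length $y_u+y_v$ from $u$ to $v$}
\end{equation}
indexed by $I\times J$ is nonsingular.
\end{dfn}

The next lemma is in the spirit of the minimal path matchings of~\cite[Sec.~3]{BSV}.

\begin{lem}\label{minor}
If $I$ is linked to $J$, then the $I\times J$ minor of $(x-A)^{-1}$ is not identically zero.
\end{lem}
\begin{proof}
Expanding as in~\eqref{walks}, we see that $x^{y_u+y_v+1}((x-A)^{-1})_{uv}$ tends to $N_{uv}$ as $x\to+\infty$.
\end{proof}

We now bound the loss in $\kappa$ when a linked set is forgotten. The proof counts the zeros of a system matrix, as in control theory~\cite{Rosenbrock}, and then argues as in Wegner's estimate~\cite{Wegner}.

\begin{thm}[Stability lemma]\label{stability}
Let $I$ and $S$ be disjoint sets of vertices of a graph $H_0$, with $I$ linked to a subset of $S$. Obtain $H$ by gluing at each $u\in I$ a random graph $F_u$ with at most $\sigma$ new vertices, independently. Assume that two independent copies of $F_u$ have the same continued fraction at $u$ with probability at most $\varepsilon^2$. Then, computing $\kappa$ in $H$ and writing $\bar\kappa=\E\,\kappa(S\cup I)$,
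\[\E\,\kappa(S)\geq\bar\kappa-\varepsilon\bar\kappa-\sqrt{2\sigma|I|\bar\kappa}-2\sigma|I|.\]
\end{thm}
\begin{proof}
Let $A_0$ be the adjacency matrix of $H_0$. Let $\mathcal K_0$ be the space $\mathcal K(S\cup I)$ computed in $H_0$, and let $\kappa_0$ be its dimension. If $P$ denotes restriction to $H_0$, then $A_0Pf$ and $PAf$ differ by a combination of the $\delta_u$ with $u\in I$. So $P\mathcal K(S\cup I)$ is $A_0$-invariant and contains $\mathcal K_0$. This shows that $\kappa_0\leq\bar\kappa$.

For real $\theta$, let $W_\theta$ be the space of vectors $f$ on $H_0$ that vanish on $S$ and satisfy
\[(\theta-A_0)f=\sum_{u\in I}c_u\delta_u\]
for some numbers $c_u=c_u(f)$. The common kernel in $W_\theta$ of the functionals $f(u)$ and $c_u$, $u\in I$, is $U_\theta=\ker(\theta-A_0)\cap\mathcal K_0^\perp$. Since $\mathcal K_0$ is invariant, $W_\theta=(W_\theta\cap\mathcal K_0)\oplus U_\theta$. Put $e_\theta=\dim(W_\theta\cap\mathcal K_0)$. We can then choose $I_\theta\subseteq I$, depending only on $H_0$ and with $|I_\theta|\leq e_\theta$, such that the functionals at the vertices of $I_\theta$ already have common kernel $U_\theta$.

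Let $I$ be linked to $J\subseteq S$, and consider the map
\[\mathcal K_0\times\R^I\to\mathcal K_0\times\R^J,\qquad(f,c)\mapsto\Big((x-A_0)f-\sum_{u\in I}c_u\delta_u,\ f|_J\Big).\]
Its determinant is a polynomial in $x$ of degree at most $\kappa_0$. It is the product of $\det(x-A_0|_{\mathcal K_0})$ and the $J\times I$ minor of $(x-A_0)^{-1}$, so it is nonzero by Lemma~\ref{minor}. At $x=\theta$ the kernel has dimension at least $e_\theta$, so the determinant vanishes to at least this order. Therefore
\begin{equation}\label{zeros}
\sum_\theta|I_\theta|\leq\kappa_0.
\end{equation}

Call the pair $(u,\theta)$ \emph{singular} if $\theta$ is an eigenvalue of $F_u\setminus u$. There are at most $\sigma|I|$ singular pairs. Write $g_u=g_{F_u}$. Every $f\in E_\theta(S)$ restricts to a vector of $W_\theta$, and $c_u=g_u(\theta)f(u)$ if $(u,\theta)$ is not singular. If $f(u)=c_u=0$ for all $u\in I_\theta$, then $f\in E_\theta(S\cup I)$. At a nonsingular pair these two conditions reduce to one, and it is void unless $u$ is $\theta$-essential in $H$. By~\eqref{hidden},
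\[\kappa(S\cup I)-\kappa(S)\leq2\sigma|I|+\#\{(u,\theta)\text{ nonsingular}:u\in I_\theta\text{ and $u$ is $\theta$-essential}\}.\]

Fix $u$ and $\theta$, and condition on all the other graphs $F_v$. By~\eqref{gluing}, the pair $(u,\theta)$ is counted only if $g_u(\theta)$ takes one prescribed finite value. Let $g_u'$ be an independent copy of $g_u$. Let $\psi_u(\theta)$ be the probability that $g_u-g_u'$ is a nonzero function vanishing at $\theta$. The square of the probability of any prescribed value is at most $\varepsilon^2+\psi_u(\theta)$. Moreover $\sum_\theta\psi_u(\theta)\leq2\sigma$, since a nonzero $g_u-g_u'$ has at most $2\sigma$ zeros. By~\eqref{zeros} and the Cauchy--Schwarz inequality, the expected number of counted pairs is at most
\[\sum_\theta\sum_{u\in I_\theta}\big(\varepsilon+\sqrt{\psi_u(\theta)}\big)\leq\varepsilon\kappa_0+\sqrt{2\sigma|I|\kappa_0}.\qedhere\]
\end{proof}

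\section{Linked Sets}\label{linked}

We have two ways of producing linked sets. The first uses nearest vertices. Given a linearly ordered set of vertices $Y$, assign each vertex to the first of its nearest vertices in $Y$, provided its component meets $Y$. The vertices assigned to $v$ form the \emph{cell} with \emph{center} $v$.

\begin{lem}\label{cells}
If $I$ is disjoint from $Y$ and its vertices lie in distinct cells, then $I$ is linked to the set of centers of these cells.
\end{lem}
\begin{proof}
Take $y_u=d(u,Y)$ on $I$ and $y=0$ on the centers. Then $N$ is triangular with positive diagonal.
\end{proof}

The next lemma will bound the size of the cells. Write $B(u,r)$ for the closed ball of radius $r$.

\begin{lem}\label{reverse}
Let $H$ have maximum degree at most $\Delta$, let $V\geq\Delta\geq 2$, and let $v$ be a vertex. At most $V^{3+\log_2V}$ vertices $u$ of the component of $v$ satisfy $|B(u,d(u,v))|\leq V$.
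\end{lem}
\begin{proof}
Let $a_r$ count such vertices at distance $r$ from $v$. Then $a_0\leq1$, $a_1\leq V$, and $a_r=0$ for $r\geq V$. Let $u$ be counted by $a_r$, with $r\geq2$. Take $u'$ on a shortest path from $u$ to $v$, at distance $\lceil r/2\rceil$ from $v$. Then $u\in B(u',\lceil r/2\rceil)\subseteq B(u,r)$. Hence $a_r\leq Va_{\lceil r/2\rceil}$, and so $a_r\leq V^{1+\lceil\log_2r\rceil}$. Summing over $r$ gives the bound.
\end{proof}

The second way uses disjoint balls that touch in pairs. The following duality between packings and cycle covers appears in the work of Eppstein~\cite{Eppstein}.

\begin{lem}\label{packing}
Let $X$ be a set of at least two vertices of a connected graph. There are a packing $y:X\to\frac12\Z$ and a permutation $\pi$ of $X$ without fixed points such that $y_u+y_{\pi(u)}=d(u,\pi(u))$ for every $u$.
\end{lem}
\begin{proof}
Choose $\pi$ without fixed points minimizing $\sum_ud(u,\pi(u))$. By duality for the assignment problem (Egerv\'ary's theorem), there are integers $a_u,b_v$ with $a_u+b_v\leq d(u,v)$ for $u\neq v$, and with equality for $v=\pi(u)$. Put $y=(a+b)/2$. Then $y_u+y_v\leq d(u,v)$ for $u\neq v$. Summing over the pairs $(u,\pi(u))$ shows that equality holds for each of them.

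It remains to make $y$ nonnegative. If $u$ has two distinct neighbors $v,v'$ on its cycle, then
\[y_v+y_{v'}\leq d(v,u)+d(u,v')=y_v+y_{v'}+2y_u,\]
so $y_u\geq0$. If $(u,v)$ is a cycle of length two and $y_u<0$, replace $(y_u,y_v)$ by $(0,d(u,v))$. This lowers $y_v$. For any other $v'$ we have $y_{v'}\leq d(v',v)-y_v\leq d(v',u)+y_u$ with the old values, so all the inequalities persist.
\end{proof}

Touching balls need not give linked sets, since $N$ may have rank one. We show that in percolation the rank is never much smaller than the size. Put $q=\max(p,1-p)$. Say that a square matrix has a \emph{positive diagonal} if its diagonal becomes positive after permuting the columns. The last step of the next proof is Odlyzko's argument~\cite{Odlyzko}.

\begin{lem}\label{matrix}
For every integer $B\geq1$ there is $C=C(B,p)$ with the following property. Let $N$ be a random $m\times m$ matrix whose row $u$ is $c_u+\sum_{a\in Q_u}\xi_ac_a$. Here the finite sets $Q_u$ are disjoint, the $\xi_a$ are independent Bernoulli variables of parameter $p$, and $c_u,c_a$ are fixed nonnegative vectors with at most $B$ nonzero entries. Then for every $D\geq1$,
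\[\PP\big(N\text{ has a positive diagonal and }\rank N<m/(CD)\big)\leq e^{-Dm}.\]
\end{lem}
\begin{proof}
Assume that the event occurs, and let $r=\rank N$. Choose a set $R$ of $r$ rows spanning the row space. Choose sets of columns $J_1,\dots,J_{B+1}$ successively, so that $J_i$ is a basis for the columns outside $J_1\cup\dots\cup J_{i-1}$. Let $J$ be their union, and let $M$ be the number of positive entries outside the rows $R$ and the columns $J$.

For large $C$, at least $m/2$ entries of the positive diagonal lie outside these rows and columns. Join two of these entries if the $2\times2$ submatrix they span has a further positive entry. By Tur\'an's theorem, this graph has an independent set of size at least $m^2/(8M)$. Such a set spans a nonsingular submatrix, so $M\geq m^2/(8r)\geq CDm/8$.

For $u\notin R$, consider the vectors $c_a$, $a\in Q_u$, that vanish on $J_i$. Let $r_{u,i}$ be the rank of their restrictions to the columns outside $J$. These restrictions cover at most $Br_{u,i}$ columns. Each $c_a$ vanishes on some $J_i$, so $M\leq Bm+B\sum_{u,i}r_{u,i}$. Hence for some $i$,
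\begin{equation}\label{many}
\sum_{u\notin R}r_{u,i}\geq\frac{CD/8-B}{B(B+1)}\,m.
\end{equation}

Now fix $R,J_1,\dots,J_{B+1}$ and $i$ satisfying~\eqref{many}, which is a deterministic condition. There are at most $(B+1)(2B+4)^m$ choices. For each $u\notin R$ select $r_{u,i}$ of the above vectors with independent restrictions, and condition on the variables $\xi_a$ that were not selected. This fixes the rows $R$ and the columns $J_i$.

If $R$ and $J_i$ have the spanning properties above, then every column outside $J$ is a combination of the columns $J_i$, and the coefficients can be read from the rows $R$. So all these columns are fixed. By independence, this determines all the selected variables. The conditional probability is thus at most $q^{\sum_ur_{u,i}}$. For large $C$, the union bound finishes the proof.
\end{proof}

For the rest of the paper, $G$ is a finite graph with degrees at most $\Delta$. Distances, paths and $\kappa$ refer to $G_p$ unless stated otherwise. The letter $C$ denotes constants that depend only on $\Delta$, $p$ and $\beta$, and may change from line to line.

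A \emph{system} of size $m$ consists of disjoint sets $U,U'$ of $m$ vertices and a packing $y:U\cup U'\to\frac12\Z$, such that $y_u+y_v=d(u,v)$ for the pairs $(u,v)$ of some bijection from $U$ to $U'$. Its matrix $N$, given by~\eqref{matrixN} on $U\times U'$, has a positive diagonal.

\begin{pps}\label{rank}
Fix a set $Z$ of $z\geq1$ vertices. With probability at least $1-1/z$, for all $m,i\geq1$, every system of size $m$ contained in $Z$ with $\max y<2^i$ satisfies
\begin{equation}\label{rankbound}
\rank N\geq\frac m{C(i+\log(z/m))}.
\end{equation}
\end{pps}
\begin{proof}
Fix $U$, $U'$ and $y$. We first bring $N$ to the form of Lemma~\ref{matrix}.

For each $u\in U$ with $y_u\geq3$, put $h_u=\lceil y_u\rceil-2$. Run a breadth-first search from $u$ until the ball $B(u,h_u-1)$ is known. The \emph{candidates} for $u$ are the new elements that the next round of this search would examine. Let $Q_u$ be the set of candidates for $u$ that are neither examined by, nor candidates for, any other $u'\in U$. Put $Q_u=\emptyset$ if $y_u<3$. Reveal all the elements outside the sets $Q_u$. The states $\xi_a$ of the remaining elements are still independent, with parameter $p$.

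Assume that $(U,U',y)$ is a system. Let $P$ be a path of $G_p$ of length $y_u+y_v$ from $u\in U$ to $v\in U'$. Each vertex of $P$ is within distance $y_u$ of $u$ or within distance $y_v$ of $v$. So it is at distance at least $y_{u'}$ from every other $u'\in U$. On the other hand, an open element that is examined by $u'$, or is a candidate for $u'$, lies within distance $h_{u'}<y_{u'}$ of $u'$. Thus $P$ uses no such element. If $y_u\geq3$, then the shortest path $P$ uses exactly one candidate for $u$, namely the element of its $h_u$-th step, and this element lies in $Q_u$.

For $a\in Q_u$, let $c_a(v)$ count the paths of $G$ of length $y_u+y_v$ from $u$ to $v$ that use $a$ at step $h_u$, and whose other elements are revealed and open. If $y_u<3$, let $c_u(v)$ count such paths with all elements revealed and open. Otherwise put $c_u=0$. We have shown that row $u$ of $N$ is $c_u+\sum_{a\in Q_u}\xi_ac_a$.

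To bound the supports, take a path counted by $c_a(v)$ or $c_u(v)$. Let $z_v$ be its first vertex more than $y_u$ steps from $u$, or $v$ if there is none. The rest of the path is open, so either $d(z_v,v)<y_v$ or $z_v=v$ and $y_v=0$. Since $y$ is a packing, different $v$ give different $z_v$. All the $z_v$ are within distance $4$ in $G$ of a fixed vertex of $a$, or of $u$, respectively. So the supports have size at most $\Delta^5$ whenever the revealed elements are compatible with $(U,U',y)$ being a system.

By Lemma~\ref{matrix}, the probability that $(U,U',y)$ is a system with $\rank N<m/(CD)$ is at most $e^{-Dm}$. Given $m\leq z/2$ and $i$, there are at most $(ez/m)^{2m}2^{2m(i+1)}$ choices of $(U,U',y)$. Taking for $D$ a large multiple of $i+\log(z/m)$, the total probability for these choices is at most $2^{-i}(m/z)^{2m}\leq2^{-i}z^{-2}$. Now sum over $m$ and $i$.
\end{proof}

Since the bound holds for all systems at once, it can be applied repeatedly.

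\begin{cor}\label{peeling}
Consider a system in $Z$, with a fixed bijection, such that every nonempty subset of its pairs satisfies~\eqref{rankbound}. Let $0<\eta\leq z$. After discarding at most $4\eta$ pairs, the remaining vertices of $U$ can be partitioned into at most $C\log^3(2+(z+\rho)/\eta)$ sets, each linked to a subset of $U'$. Here $\rho$ is the sum of $d(u,v)$ over the remaining pairs.
\end{cor}
\begin{proof}
Let class $i\geq1$ consist of the pairs with $2^{i-1}\leq d(u,v)<2^i$. If it has at most $2\eta/i^2$ pairs, discard it. Otherwise, take a largest nonsingular submatrix of its matrix. The rows of this submatrix form a set linked to a subset of $U'$. Set the pairs of these rows aside, and repeat with the other pairs of the class. When at most $\eta/i^2$ pairs are left, discard them. In total at most $4\eta$ pairs are discarded.

Put $L=\log(2+(z+\rho)/\eta)$. A class that is not entirely discarded keeps at least $\eta/i^2$ pairs. So $\rho\geq2^{i-1}\eta/i^2$, which gives $i\leq CL$. By~\eqref{rankbound}, each repetition sets aside a fraction at least $1/(CL)$ of the pairs left in the class. Hence each class needs at most $CL^2$ repetitions.
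\end{proof}

\section{Distinct Eigenvalues}\label{proof}

In this section $G$, $n$ and $\ell$ are as in Theorem~\ref{distinct}. We begin by finding the random graphs needed in the Stability Lemma~\ref{stability}.

Let $s\geq1$, and let $\gamma=(\gamma_0,\dots,\gamma_{20s})$ be a shortest path of $G$. Let $F$ and $T$ be the sets of vertices within distance $1$ and $2$ of $\gamma$ in $G$, respectively. We call $T$ a \emph{tile}. Its elements are the vertices of $T$ in the site model, and the edges with an end in $F$ in the bond model. A tile has at most $Cs$ vertices and elements.

For each $u\in T\setminus F$, fix a path $u,u',\gamma_i$ of $G$. Reversing the numbering of $\gamma$ if necessary, assume that $i\leq10s$. The \emph{spine} for $u$ is the path $u,u',\gamma_i,\dots,\gamma_{i+10s}$. For $1\leq j\leq s$ fix a neighbor $t_j$ of $\gamma_{i+10j}$ outside $\gamma$. It exists because $\gamma$ is induced and the degrees are at least three. The $j$-th \emph{tooth} is the vertex $t_j$ in the site model, and the edge $\gamma_{i+10j}t_j$ in the bond model.

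The tile \emph{carries a comb with root $u$} if the elements of the spine are open and all its other elements, except possibly the teeth, are closed. The \emph{comb} is then the subgraph of $G_p$ formed by the spine and the open teeth. It has at most $13s$ vertices besides $u$, and it meets the rest of $G_p$ only at $u$. For different $u$ these events are disjoint, and each has probability at least $e^{-Cs}$.

\begin{lem}\label{combs}
Different sets of open teeth give different continued fractions at the root.
\end{lem}
\begin{proof}
Let $j$ be the first tooth at which the two sets differ. When this tooth is open, $t_j$ is at distance $h\leq10j+3$ from $u$ in the comb. For $j'>j$, the vertex $t_{j'}$ is at distance at least $10j+7$ from $u$ in $G$, so no closed walk of length $2h$ at $u$ reaches it. Hence the comb containing the $j$-th tooth has strictly more such walks. Now use~\eqref{walks}.
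\end{proof}

Let $L_0$ be an integer, sufficiently large in terms of $\Delta$, $p$ and $\beta$. The constants $C$ never depend on it. For $k\geq0$ put
\[L_{k+1}=L_k^4,\qquad s_k=\left\lceil\frac{100\log L_k}{\log(1/q)}\right\rceil,\qquad V_k=\Delta^{6L_k}.\]
By Lemma~\ref{combs}, combs with $s_k$ teeth satisfy the hypothesis of the Stability Lemma~\ref{stability} with $\varepsilon=L_k^{-50}$ and $\sigma\leq C\log L_k$. We prove Theorem~\ref{distinct} with $c=1/(L_0V_0)$.

For each vertex $v$ and each $k$, fix a shortest path of $G$ of length $20s_k$ starting at $v$, if there is one. Its tile is the tile of \emph{level} $k$ at $v$. It lies within distance $L_k/2$ of $v$ in $G$, and it exists whenever the component of $v$ in $G$ has at least $V_k$ vertices.

Mark each tile of level $k$ with probability $\Delta^{-4L_k}$, independently of each other and of the percolation. A marked tile of level $k$ at $v$ is \emph{kept} unless, for some $j\geq k$, another tile of level $j$ is marked at a vertex within distance $2L_j$ of $v$ in $G$. A marked tile of level $k$ fails to be kept with probability at most
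\[\sum_{j\geq k}\Delta^{2L_j+1-4L_j}\leq\Delta^{-L_k}.\]
The kept tiles are disjoint. Let $Z$ be their union and put $z=|Z|$. From now on we only consider combs carried by kept tiles, and $Y_k$ denotes the set of roots of level $k$. Distinct vertices of $Y_0$ are at distance at least $L_0$.

The \emph{skeleton} records the marks, the combs with their roots, and the states of all elements other than the teeth of these combs. Given the skeleton, the teeth are independent with parameter $p$. No path between two roots enters a comb. So the skeleton determines the distances and the numbers of shortest paths between roots, and these do not change when combs are deleted.

Run a breadth-first search of $G_p$ from a vertex $v$, and stop when $V_k$ vertices have been found. Call $v$ \emph{$k$-bad} if the search finds $V_k$ vertices and none of them is in $Y_k$.

\begin{lem}\label{bad}
Every vertex is $k$-bad with probability at most $9\Delta^{-L_k}$.
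\end{lem}
\begin{proof}
Put $M=\Delta^{2L_k}$. The search is independent of the marks. Given that it finds $V_k$ vertices, the number of marked tiles of level $k$ at these vertices is binomial with mean $M$. The number of those that are not kept has mean at most $M\Delta^{-L_k}$. By the inequalities of Chebyshev and Markov, at least $M/4$ are kept, except with probability $8\Delta^{-L_k}$.

Now condition on the marks. Consider a kept tile of level $k$ that does not contain $v$, at the moment when the search first examines one of its elements. This element is a vertex $u\in T\setminus F$, or an edge at a vertex $u\in T\setminus F$ that was already found. Reveal all the elements of the tile at that moment. With conditional probability at least $e^{-Cs_k}\geq L_k^{-C}$, it carries a comb with root $u$, and then the search finds $u$. The probability that $M/4-1$ such trials all fail is at most $\Delta^{-L_k}$.
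\end{proof}

Let $X_0$ be the set of roots in $Y_0$ whose cluster, with all teeth closed, has at least $\ell/L_0$ vertices. It is determined by the skeleton. Put $w=|X_0|$ and $\bar w=\E\,w$.

\begin{lem}\label{start}
We have $\bar w\geq\Delta^{-5L_0}n$ and $\E\,z\leq L_0^C\bar w$.
\end{lem}
\begin{proof}
Assume that the cluster of $v$ has at least $\ell\geq L_0V_0$ vertices, and let $T$ be the tile of level $0$ at $v$. Deleting $T$ splits the cluster into at most $\Delta|T|$ pieces. So one piece has at least $2\ell/L_0$ vertices. It is joined to some $u\in T\setminus F$ by an edge of $G$, which is open in the bond model.

The existence of such a piece and such a $u$ is an event that does not involve the elements of the tile. Given this event, with probability at least $\frac12\Delta^{-4L_0}L_0^{-C}$ the tile is kept and carries a comb with root $u$. Closing all teeth removes at most half of a cluster and does not disconnect the rest, so then $u\in X_0$. Summing over $v$ gives $\bar w\geq\Delta^{-4L_0}L_0^{-C}n$. Finally,
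\[\E\,z\leq n\sum_kCs_k\Delta^{-4L_k}\leq Cn\Delta^{-4L_0}\log L_0.\qedhere\]
\end{proof}

We next thin $X_0$ down to at most one vertex per cluster. We use the theorem of Beck and Fiala~\cite{BF}: vectors of $\ell^1$-norm at most $1$ can be given signs so that their sum has $\ell^\infty$-norm at most $2$.

The construction produces sets of roots $X_0,X_1,\dots,X_\tau$, and every choice in it is made as a function of the skeleton. A member of the current set is \emph{live} if its cluster contains another member. We stop when no member is live. The steps are grouped in stages $k=0,1,\dots$, and at the start of stage $k$ all live members belong to $Y_k$. In stage $k$ we use the cells of $Y_{k+1}$, and a cluster that misses $Y_{k+1}$ counts as a single cell without center. Put $M_k=2^{L_{k+1}^3}$. The stage has $2L_{k+1}^3$ merging steps, followed by one jumping step.

\begin{enumerate}[label=(\alph*)]
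\item \emph{Dropping.} At the start of the first step of the stage, drop members from each cell that has more than $M_k$ of them, until $M_k$ are left.

\item \emph{Merging.} Apply Lemma~\ref{packing} to the live members of each cluster. Cut the cycles of $\pi$ into paths with two or three vertices, and color each path properly with two colors. From each path remove one color class. Each removed member gets as \emph{partner} a neighbor on its path.

To choose the classes, associate to each path the vector, indexed by the cells, that counts its members with a sign given by their color. This vector has $\ell^1$-norm at most $3$. By the Beck--Fiala theorem, we can arrange that a cell with $a$ live members keeps at most $a/2+3$ of them.

\item \emph{Jumping.} Remove every live member, and add the center of its cell, which becomes its partner.
\end{enumerate}

A merging step removes at least a third of the live members of each cluster. So before the jumping step a cell without center has no live member, and the step is well defined. A merging step also halves the excess over $6$ of the number of members in each cell. So before the jumping step every cell has at most six members.

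Thus a vertex is the partner of at most two members in a merging step, and of at most six in a jumping step. The number of live members never increases, and step $t$ removes at most $(2/3)^{(t-1)/2}w$ of them. In particular the process stops. If $t_k$ is the first step of stage $k$, then $t_k\leq3L_k^3$, and $t_k\geq L_k$ for $k\geq1$. All steps $t$ of stage $k$ satisfy $t\leq3L_k^{12}$.

\begin{lem}\label{dropped}
Let $b_k$ be the number of members dropped in stage $k$, and put $b=\sum_k7^{t_k}b_k$. Then $\E\,b\leq\bar w/40$.
\end{lem}
\begin{proof}
Let $u$ lie in the cell with center $v\in Y_{k+1}$. If $u$ is not $(k+1)$-bad, then the search from $u$ finds all the vertices closer to $u$ than $v$. Hence $|B(u,d(u,v))|\leq(\Delta+1)V_{k+1}$. By Lemma~\ref{reverse}, the cell has at most $M_k$ such vertices. A cell without center either has fewer than $V_{k+1}\leq M_k$ vertices or consists of $(k+1)$-bad vertices.

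So $b_k$ is at most the number of $(k+1)$-bad vertices. By Lemmas~\ref{bad} and~\ref{start},
\[\E\,b\leq9n\sum_k7^{3L_k^3}\Delta^{-L_k^4}\leq\bar w/40.\qedhere\]
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{distinct}]
Let $\mathcal E$ be the event that
\[w\geq\bar w/10,\qquad z\leq10(\E\,z/\bar w)\,w,\qquad b\leq w/4,\]
and that~\eqref{rankbound} holds for all systems formed by roots. It is determined by the skeleton. The outcomes where the first condition fails contribute at most $\bar w/10$ to $\E\,w$. The same holds for the second condition and, by Lemma~\ref{dropped}, for the third. Since $w\leq z$, Proposition~\ref{rank}, applied given the marks, shows that the outcomes where~\eqref{rankbound} fails contribute at most $1$. As $n\geq\ell\geq L_0V_0$, Lemma~\ref{start} gives
\begin{equation}\label{goodevent}
\E[w\mathbf 1_{\mathcal E}]\geq\tfrac7{10}\bar w-1\geq\bar w/2\geq cn.
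\end{equation}

Fix a skeleton in $\mathcal E$. Write $\bar\kappa(S)$ for the expectation of $\kappa(S)$ over the teeth. We will show that $\bar\kappa(X_\tau)\geq w$. The set $X_\tau$ has at most one vertex in each cluster, and the clusters it meets have at least $\ell/L_0\geq c\ell$ vertices. So the theorem will follow from~\eqref{goodevent}.

We define subsets $S_t\subseteq X_t$ backwards, starting with $S_\tau=X_\tau$. Given $S_t$, put in $S_{t-1}$ the members of $X_{t-1}\cap S_t$. Then consider the members removed in step $t$ whose partner lies in $S_t$.
\begin{itemize}
\item In a jumping step, put all of them in $S_{t-1}$. By Lemma~\ref{cells}, they split into at most six sets, each linked to a subset of $S_t$.
\item In a merging step, they form with their partners at most two systems. Apply Corollary~\ref{peeling} to each system, with $\eta_t=8^{-t}w/100$. Put in $S_{t-1}$ the members that are not discarded.
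\end{itemize}

Each vertex of $X_t$ accounts for at most seven members of $X_{t-1}$, namely itself and those having it as partner. Hence $|X_{t-1}\setminus S_{t-1}|$ is at most $7|X_t\setminus S_t|+8\eta_t$ plus the number of members dropped in step $t$. It follows that
\[|X_0\setminus S_0|\leq b+\sum_{t\geq1}7^{t-1}\cdot8\eta_t\leq w/2.\]
The vertices of $S_0$ are at mutual distance at least $L_0$, and their clusters have at least $V_0$ vertices. So Lemma~\ref{paths}, with $y=L_0/2$, gives
\begin{equation}\label{initial}
\bar\kappa(S_0)\geq L_0w/4.
\end{equation}

Consider step $t$, in stage $k$, and assume that $\bar\kappa(S_{t-1})\geq L_0w/8$. Write $\bar\kappa(S_{t-1}\cup S_t)=\lambda w$. Then
\[L_0/8\leq\lambda\leq n/w\leq\Delta^{6L_0}.\]
The set $S_{t-1}\setminus S_t$ consists of $m\leq(2/3)^{(t-1)/2}w$ roots of level $k$. It is partitioned into $r$ sets, each linked to a subset of $S_t$. In a merging step, both ends of every pair that was not discarded lie in $S_{t-1}\cup S_t$. So by Lemma~\ref{paths} the number $\rho$ of Corollary~\ref{peeling} is at most $\lambda w$. Also $z\leq L_0^Cw$. For both kinds of step we conclude that
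\begin{equation}\label{rounds}
r\leq C(t+\log\lambda)^3.
\end{equation}

Remove these $r$ sets from $S_{t-1}\cup S_t$ one at a time. For each of them, condition on the teeth of all the other combs and apply the Stability Lemma~\ref{stability}, with $H_0$ the graph obtained by deleting the combs at this set but not their roots. Then average, using the concavity of the square root. Summing the losses and using the Cauchy--Schwarz inequality, we obtain $\bar\kappa(S_t)\geq(1-\varepsilon_t)\lambda w$, where
\[\varepsilon_t=rL_k^{-50}+\sqrt{\frac{2\sigma rm}{\lambda w}}+\frac{2\sigma m}{\lambda w},\qquad\sigma\leq C\log L_k\leq Ct\log\lambda.\]

By~\eqref{rounds}, $r\leq CL_k^{36}$, and stage $k$ has at most $3L_k^{12}$ steps. So the first terms of the $\varepsilon_t$ add up to at most $C\sum_kL_k^{-2}$. Again by~\eqref{rounds},
\[\frac{\sigma(r+1)m}{\lambda w}\leq Ct^4(2/3)^{t/2}\,\frac{\log^4\lambda}\lambda\leq Ct^4(2/3)^{t/2}L_0^{-1/2}.\]
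So the other terms add up to at most $CL_0^{-1/4}$. For large $L_0$ these bounds have total at most $1/2$. Since $\lambda w\geq\bar\kappa(S_{t-1})$, it follows from~\eqref{initial}, by induction on $t$, that $\bar\kappa(S_t)\geq L_0w/8$ for every $t$. In particular $\bar\kappa(X_\tau)\geq w$.
\end{proof}

\begin{cor}\label{giant}
Let $G$ have $n$ vertices and degrees between $3$ and $\Delta$. If $G_p$ has a cluster of size at least $\beta n$ with probability at least $\beta$, then $\E\,\nu(G_p)\geq c'n$, where $c'=c'(\Delta,p,\beta)>0$.
\end{cor}
\begin{proof}
For bounded $n$ use $\nu\geq1$. Otherwise apply Theorem~\ref{distinct} with $\beta^2$ in place of $\beta$ and with $\ell=\beta n$. The sum has at most $1/(c\beta)$ terms, and each is at most $\nu(G_p)$.
\end{proof}

\section{Applications}\label{applications}

\subsection{The Continuous Part of $\mu_p$}

To pass to the limit, we need to know that an atom of $\mu_p$ comes from an eigenvalue of high multiplicity. This follows from an integrality argument of the type introduced by L\"uck~\cite{Luck}; see also~\cite{ATV}.

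\begin{lem}\label{luck}
Let $H$ have $n$ vertices and degrees at most $\Delta$, and let $0<\varepsilon<1$. Put $\eta=\log(2\Delta)/\log(\Delta/\varepsilon)$. If an interval of length $2\varepsilon$ contains $a\geq1$ eigenvalues of $H$, counted with multiplicity, then one of them has multiplicity at least $a-\sqrt\eta\,n$.
\end{lem}
\begin{proof}
List the eigenvalues with multiplicity. The product of $\theta_i-\theta_j$ over the ordered pairs with $\theta_i\neq\theta_j$ is a nonzero algebraic integer fixed by Galois conjugation. So it has absolute value at least $1$. Every factor has absolute value at most $2\Delta$, so at most $\eta n^2$ factors have absolute value at most $2\varepsilon$. If $m$ is the largest multiplicity in the interval, then $a(a-m)\leq\eta n^2$, and hence $a-m\leq\sqrt\eta\,n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{continuous}]
If the cluster of $o$ is almost surely finite, then $\mu_p$ is carried by the countable set of eigenvalues of finite graphs.

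Assume that it is infinite with probability $2\beta>0$. Take finite graphs of bounded degree converging to $(G,o)$. Only a vanishing fraction of their vertices has degree less than three. Join each such vertex to three vertices of its own new copy of $K_4$. This does not change the limit, so we may assume that all degrees lie between $3$ and some $\Delta$.

Let $c$ be the constant of Theorem~\ref{distinct}, and fix $\ell\geq1/c$. Lying in a cluster of size at least $\ell$ is a local event, so the hypothesis of that theorem holds far enough along the sequence. Also, the expected empirical eigenvalue distributions of the percolated graphs converge weakly to $\mu_p$, because their moments do.

Let $\Theta\subset\R$ be finite, and let $\varepsilon$ be so small that the intervals $(\theta-\varepsilon,\theta+\varepsilon)$, $\theta\in\Theta$, are disjoint. Consider one of the percolated graphs, with $n$ vertices and with $a$ eigenvalues in the union of these intervals. By Lemma~\ref{luck}, there are at most $|\Theta|$ eigenvalues whose multiplicities add up to at least $a-|\Theta|\sqrt\eta\,n$. A cluster $K$ in which these eigenvalues have total multiplicity $m_K\leq|K|$ satisfies $\nu(K)\leq|K|-m_K+|\Theta|$. Therefore
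\[\sum_{|K|\geq c\ell}\nu(K)\leq n-a+|\Theta|\sqrt\eta\,n+\frac{|\Theta|n}{c\ell}.\]
Take expectations, divide by $n$ and pass to the limit. The intervals are open, so
\[c\leq1-\mu_p(\Theta)+|\Theta|\sqrt\eta+\frac{|\Theta|}{c\ell}.\]
Letting $\varepsilon\to0$ and $\ell\to\infty$ gives $\mu_p(\Theta)\leq1-c$. As $\Theta$ is arbitrary, the continuous part has mass at least $c$.
\end{proof}

The proof shows that the mass of the continuous part is bounded below in terms of the degree bound, $p$ and the probability of an infinite cluster alone. It does not show that this part is absolutely continuous. It also says nothing about graphs that are not sofic, because Proposition~\ref{rank} is a counting argument in a finite graph.

\subsection{Lamplighter Groups}

The graph of Theorem~\ref{gz} is a Cayley graph of an amenable group of exponential growth. So its critical probability $p_c$ is less than $1$~\cite{Lyons}. By Theorem~\ref{continuous}, its measure $\mu_p$ has a continuous part for $p_c<p<1$, although it is purely atomic both for $p<p_c$ and for $p=1$. Thus deleting edges at random can create a continuous part, and the total mass of the atoms need not be monotone in $p$.

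We finish with the converse of Theorem~\ref{lnw}.

\begin{cor}\label{lamplighter}
Let $\Gamma$ be a finitely generated sofic group with a fixed simple Cayley graph, and let $\Lambda$ be a nontrivial finite group. The spectral measure of the lamplighter walk on $\Lambda\wr\Gamma$ is purely atomic if, and only if, site percolation on $\Gamma$ with $p=1/|\Lambda|$ has only finite clusters.
\end{cor}
\begin{proof}
Let $\Delta$ be the degree of the Cayley graph. We recall the computation of~\cite{LNW}. Given that the walker follows a closed walk of length $j\geq1$ visiting $r$ distinct vertices, all the lamps end in their initial state with probability $|\Lambda|^{-r}=p^r$. This is also the probability that the walk is contained in $G_p$. So the return probability at time $j$ is $\Delta^{-j}$ times the $j$-th moment of $\mu_p$, and the spectral measure of the walk is a rescaling of $\mu_p$.

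If $\Delta\geq3$, apply Theorem~\ref{continuous}. If $\Delta\leq2$, all clusters are finite and $\mu_p$ is purely atomic.
\end{proof}

\end{document}
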